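\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{On commuting automorphisms of projective manifolds\footnote{{\bf Mathematics Subject Classification:} 37F80, 14J50, 14E30. {\bf Key words:} commuting maps, entropy, Kummer example, nef class.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

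\begin{abstract}
We show that two commuting automorphisms of a complex projective manifold of any dimension, generating a group $\Z^2$ of positive entropy, either preserve a fibration or come from affine maps of an abelian variety. We assume that the group contains a cohomologically hyperbolic element, or that the anticanonical class is pseudo-effective.
\end{abstract}

\section{Introduction}
The subject of this paper is the equation
\begin{equation}
f_1\circ f_2=f_2\circ f_1
\end{equation}
between holomorphic self-maps of a complex manifold $X$. Two iterates of one map satisfy it, and one expects the other solutions to be built from algebraic groups. On $\PP^1$ this is a theorem of Julia, Fatou and Ritt \cite{Ju,Fa,Ri}. Dinh \cite{Di} found the solutions among the polynomial maps of $\C^2$ that extend to $\PP^2$. Dinh and Sibony \cite{DS1} treated endomorphisms of $\PP^k$ with multiplicatively independent degrees, and Kaufmann \cite{Kau} completed the case of $\PP^2$. See \cite{JSX} for polarized endomorphisms and \cite{NZ} for skew products.

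The proofs on $\PP^k$ use the critical set or the abundance of repelling periodic points. Neither is available for automorphisms, which are the maps considered here. Let $X$ be a projective manifold of dimension $n$, and let $G$ be the group generated by two commuting automorphisms $f_1,f_2$. The independence of the degrees is replaced by the condition
\begin{equation}
f_1^a\circ f_2^b\ \text{ has positive entropy for all }(a,b)\in\Z^2\setminus\{(0,0)\}.
\end{equation}
Two kinds of solutions of (1), (2) are known.

\begin{example}
Let $T$ be an abelian variety and $F$ a finite group of automorphisms of $T$. Affine automorphisms of $T$ which normalize $F$ act on $T/F$. A map, or a pair of maps, is called {\it Kummer} if it is birationally conjugate to one obtained in this way. For instance, let $\cO$ be the ring of integers of a totally real field of degree $n\ge3$ and $E$ an elliptic curve. Two multiplicatively independent units act on $T=\cO\otimes E$, and they give a solution on an equivariant resolution of $T/\pm1$.
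\end{example}

\begin{example}
Let $g_1,g_2$ be automorphisms of positive entropy of two surfaces $S_1,S_2$. Then $(g_1,\mathrm{id})$ and $(\mathrm{id},g_2)$ form a solution on $S_1\times S_2$, which in general is not Kummer.
\end{example}

We say that $G$ {\it preserves a fibration} if there is a dominant rational map $X\dashrightarrow X'$, with $0<\dim X'<n$, such that every element of $G$ induces a birational map of $X'$. Otherwise $G$ is {\it primitive}. An automorphism $f$ is {\it cohomologically hyperbolic} if one of its dynamical degrees $d_p(f)$, the spectral radii of $f^*$ on $H^{p,p}(X)$, exceeds all the others. We prove:

\begin{theorem}
Let $f_1,f_2$ be automorphisms of a projective manifold $X$ satisfying (1) and (2). Assume one of the following:
\begin{enumerate}
\item[(a)] some element of $G$ is cohomologically hyperbolic;
\item[(b)] $-K_X$ is pseudo-effective, for example $c_1(X)=0$.
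\end{enumerate}
Then $G$ preserves a fibration or the pair $(f_1,f_2)$ is Kummer.
\end{theorem}

This is an algebraic counterpart of the principle of Katok and Spatzier \cite{KS} that a higher rank action with an Anosov element is homogeneous unless it has a factor of rank one. Condition (a) plays the role of the Anosov element.

\begin{corollary}
Let $f_1,f_2$ be commuting automorphisms satisfying (a). There is an equivariant dominant rational map from $X$ to a projective manifold $X'$ of positive dimension, on which $G$ acts by automorphisms, such that the induced pair is Kummer or fails to satisfy (2).
\end{corollary}

\begin{corollary}
Let $f$ be an automorphism of positive entropy which preserves no fibration and is not Kummer. Assume that $f$ is cohomologically hyperbolic or that $-K_X$ is pseudo-effective. If an automorphism $g$ commutes with $f$, then $f^ag^b$ has zero entropy for some integers $a$ and $b\neq0$.
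\end{corollary}

Dinh and Sibony \cite{DS2} proved that a commutative group of positive entropy has rank at most $n-1$. Zhang \cite{Zh} showed that groups of rank $n-1\ge2$ are Kummer when $X$ is not rationally connected. Hu and Li \cite{HL} studied rank $n-2$, and Cantat and Zeghib \cite{CZ} studied lattices of rank $n-1$. In these works the rank is tied to the dimension. In rank $n-1$ the sum of the nef eigenclasses is big, and no two of their characters are opposite. This forces $c_2(X)$ to vanish against their products. In rank two the sum need not be big, and Example 2 shows that $c_2(X)$ need not vanish. One therefore has to {\it construct} a fibration when it does not vanish. This is the purpose of Proposition 2, which involves no dynamics.

We do not treat non-projective K\"ahler manifolds, and we do not know whether Theorem 1 holds with neither (a) nor (b).

In Section 2 we construct three independent nef eigenclasses, by the method of \cite{DS2}. Section 3 concerns sheaves with vanishing Chern numbers, and Section 4 relates Chern classes to Seshadri constants. The proof of Theorem 1 fills the last three sections. We first pass to a suitable birational model; the minimal model program was brought to this problem by Zhang \cite{Zh}. We then find an invariant Zariski open set whose fundamental group has an infinite linear image. For this we cut by hypersurfaces until a nef class becomes big, as Hu and Xiao do for divisors \cite{HX}. Finally we apply a theorem of Cadorel, Deng and Yamanoi \cite{CDY}, which we cite from a preprint. Other borrowed ideas are credited where they occur.

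Varieties are complex and irreducible. We write $N^1(X)$ for the space of real numerical classes of divisors, and $\alpha\preceq\beta$ if $\beta-\alpha$ is nef. A class and its pull-backs have the same name. Products are taken in the real cohomology of $X$, or of a resolution. The product of a pseudo-effective class with nef classes contains a closed positive current, so it is zero as soon as its degree is zero. For $L$ nef, $\nu(L)$ is the largest $k$ with $L^k\ne0$. It does not increase under restriction to a subvariety. We say that $L$ has {\it maximal nef dimension} if $L\cdot C>0$ for every curve $C$ through a very general point; this is a birational property. If $L$ is nef and big, a subvariety $V$ is {\it null} if $L^{\dim V}\cdot V=0$. By Kodaira's lemma the null subvarieties lie in a proper algebraic subset.

\section{Some properties of invariant classes}
Let $1\le d\le n$. A nonzero symmetric $d$-linear form $\Phi$ on $N^1(X)$ is {\it admissible} if it is a limit of forms $(x_1,\dots,x_d)\mapsto tH_1\cdots H_{n-d}\,x_1\cdots x_d$ with $t>0$ and $H_j$ ample. A nonzero product of $n-d$ nef classes is an example. Put $\Phi_x=\Phi(x,\cdot)$ and $\Phi_{x,y}=\Phi(x,y,\cdot)$. We call $x$ {\it $\Phi$-positive} if $\Phi_x$ and, when $d\geq2$, $\Phi_{x,x}$ are non-negative on nef classes. Nef classes are $\Phi$-positive.

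\begin{lemma}
Let $\Phi$ be admissible with $d\ge2$. Let $x,y$ be $\Phi$-positive, with $\Phi_x\ne0$, $\Phi_y\ne0$ and $\Phi_{x,y}=0$. Then $\Phi_x=c\,\Phi_y$ for some $c>0$.
\end{lemma}
\begin{proof}
The forms $\Phi,\Phi_x,\Phi_y$ are nonzero and non-negative on nef classes, hence positive on ample ones. Take $h_2,\dots,h_d$ ample and put $Q=\Phi(\cdot,\cdot,h_3,\dots,h_d)$. By the Hodge index theorem $Q$ has exactly one positive eigenvalue. Put $c=Q(x,h_2)/Q(y,h_2)$ and $z=x-cy$. Then $Q(z,h_2)=0$ and $Q(z,z)\ge0$, so $z\in\ker Q$. Thus $c$ does not depend on $h_2$. By symmetry it depends on no $h_j$.
\end{proof}

\begin{lemma}
Under (1) and (2), there are nonzero nef classes $L_1,L_2,L_3$ and distinct homomorphisms $\chi_i:G\to\R$ with $g^*L_i=e^{\chi_i(g)}L_i$. If $\nu_i=\nu(L_i)$, then $L_1^{\nu_1}L_2^{\nu_2}L_3^{\nu_3}\ne0$.
\end{lemma}
\begin{proof}
The logarithms of the moduli of the eigenvalues of $G=\Z^2$ on $N^1(X)$ are linear forms on $\R^2$. Suppose they have a common zero $v\ne0$. Take $g\ne0$ in $\Z^2$ very close to the line $\R v$. The eigenvalues of $g^*$ are algebraic integers of bounded degree, and all their conjugates have modulus close to $1$. So they are roots of unity, which contradicts (2).

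The linear forms therefore span $(\R^2)^*$. Their sum is zero, because $\det g^*=\pm1$. Hence their convex hull has at least three vertices. Given a vertex $\chi$, choose $g$ at which $\chi$ is larger than the other forms. By Birkhoff's Perron--Frobenius theorem, the cone of nef classes with $g^*L=e^{\chi(g)}L$ is nonzero. It is $G$-invariant, so it contains a common eigenvector, whose character must be $\chi$.

We use multi-indices. Suppose that $L^aL_i\ne0$, $L^aL_j\ne0$ and $L^aL_iL_j=0$, with $i\ne j$. Then $L^aL_i$ and $L^aL_j$ are proportional as forms on $N^1(X)$. This follows from Lemma 1 if $|a|\le n-2$, and is obvious if $|a|=n-1$. Applying $G$ gives $\chi_i=\chi_j$, which is false. So there is no minimal $b\le(\nu_1,\nu_2,\nu_3)$ with $L^b=0$, since such a $b$ would have two nonzero entries.
\end{proof}

\begin{lemma}
If $G$ is primitive, each $L_i$ has maximal nef dimension.
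\end{lemma}
\begin{proof}
This is the construction of the nef reduction \cite{Ba}. Suppose that a complete family of $1$-cycles of $L_i$-degree zero covers $X$. All components of its members have degree zero, and the same holds for its translates by $G$. For a finite set $S\subset G$, let $\pi_S$ be Campana's quotient of $X$ by chains of curves from the translates by $S$ \cite[IV.4.16]{Ko}. Choose $S\neq\emptyset$ so that the base has minimal dimension. Then $\pi_S$, $\pi_{S\cup gS}$ and $\pi_{gS}$ define the same fibration for every $g$, so $\pi_S$ is $G$-invariant. Its fibres have positive dimension, so its base is a point. Every curve is then numerically a combination of components of our cycles \cite[IV.3.13.3]{Ko}. Hence $L_i=0$, a contradiction.
\end{proof}

\begin{lemma}
Let $f$ be a cohomologically hyperbolic automorphism. Let $\Phi$ be an admissible form which $f$ multiplies by a positive constant. If $x$ is $\Phi$-positive and $f^*x=x$, then $\Phi_x=0$.
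\end{lemma}
\begin{proof}
We first recall why $f$ fixes no nonzero movable curve class $\gamma$ (see \cite{Xie}). Let $d_p$ be the largest dynamical degree and $\omega$ an ample class. Put $A=(f^t)^*\omega+(f^{-t})^*\omega$. As $t\to\infty$,
$$A^n\ge c\,d_p^{2t},\qquad A^{n-1}\omega\le e^{o(t)}\max_a(d_ad_{a+1})^t,$$
because $d_{n-1-a}(f^{-1})=d_{a+1}(f)$. By Siu's inequality \cite[2.2.15]{Laz}, $A-3\omega$ is big for large $t$. But a fixed $\gamma$ would give $(A-3\omega)\gamma=-\omega\gamma<0$.

We now use induction on $d$. If $d=1$, then $\Phi$ is a movable curve class, and $\Phi(x)\ne0$ would force it to be fixed. Let $d\ge2$ and suppose $\Phi_x\ne0$. Let $V=N^1(X)/\{y:\Phi_y=0\}$, and let $\mathcal K\subset V$ be the closure of the image of the nef cone. Its elements are $\Phi$-positive, so it contains no line.

Let $y\in\mathcal K$ be an eigenvector of $f$. The form $\Phi_y$ is admissible, it is multiplied by a positive constant, and $x$ is $\Phi_y$-positive. By induction $\Phi_{x,y}=0$. By Lemma 1, $y$ is proportional to $x$ in $V$, so its eigenvalue is $1$. Birkhoff's theorem, applied to $f^{\pm1}$, now shows that all eigenvalues of $f$ on $V$ have modulus $1$.

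The curve classes $\Phi(h_1,\dots,h_{d-1},\cdot)$ with $h_j$ nef are movable. They generate a nonzero closed invariant cone in $V^*$ which contains no line. This cone contains an eigenvector. Its eigenvalue is positive and of modulus $1$, so we have a fixed movable class, a contradiction.
\end{proof}

\section{Sheaves of degree zero}
Let $V$ be a projective manifold of dimension $k$ and $\gamma$ a product of $k-1$ nef classes. A torsion-free sheaf $\cE$ is {\it $\gamma$-neutral} if $c_1(\cE)\gamma=0$ and $c_1(\cS)\gamma\le0$ for all $\cS\subset\cE$. A neutral vector bundle stays neutral under generically finite pull-back, by Galois descent of the maximal destabilizing subsheaf.

We use Bogomolov's inequality in the form of \cite[Theorem 3.2]{Lan}. Let $D_1,\dots,D_{k-1}$ be nef $\Q$-divisors with nonzero product. A torsion-free sheaf of rank $r$ which is semistable for this product satisfies $(2r\,\ch_2-c_1^2)D_2\cdots D_{k-1}\le0$. The next proof adapts that of Langer's restriction theorem \cite[Theorem 3.1]{Lan}.

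\begin{lemma}
Let $\Theta$ be a product of $k-2$ nef classes and $B$ a nef class with $B^2\Theta>0$. Let $\cE$ be $B\Theta$-neutral.
\begin{enumerate}
\item[(i)] We have $\ch_2(\cE)\Theta\le0$. If equality holds, it also holds for every saturated subsheaf of degree zero.
\item[(ii)] Suppose that equality holds, that $\cE$ is locally free, and that $B$ is the class of a base point free linear system. Then the restriction of $\cE$ to a very general member is $\Theta$-neutral.
\end{enumerate}
\end{lemma}
\begin{proof}
Approximate $B$ and the factors of $\Theta$ by ample $\Q$-classes which are larger for $\preceq$. This gives sequences $B_\e$ and $\Theta_\e$; in (ii) we keep $B_\e=B$. Put $\delta=B_\e^2\Theta_\e$. The degrees of the subsheaves of $\cE$ with respect to a bounded family of products of nef classes are bounded above. So all subsheaves have $B_\e\Theta_\e$-degree at most some $\eta_\e\to0$. We may assume $|c_1(\cE)B_\e\Theta_\e|\le\eta_\e$.

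(i) Let the Harder--Narasimhan factors for $B_\e\Theta_\e$ have ranks $r_i$ and first Chern classes $r_i\xi_i$. Their slopes $a_i=\xi_iB_\e\Theta_\e$ tend to $0$. The inequalities of Bogomolov and Hodge give
$$2\ch_2(\cE)\Theta_\e\le\sum r_i\xi_i^2\Theta_\e\le\sum r_ia_i^2/\delta\longrightarrow0 .$$
If $\cS$ is saturated of degree zero, both $\cS$ and $\cE/\cS$ are neutral. The second assertion follows by additivity.

(ii) Blow up the base locus of a very general pencil, and let $\phi$ be the class of a fibre. Then $\phi^2=0$ and $B\phi\Theta_\e=\delta$. Extend the Harder--Narasimhan filtration of the generic fibre to a filtration of the pull-back of $\cE$ by saturated subsheaves. Define $r_i,\xi_i,a_i$ as above, and put $b_i=\xi_i\phi\Theta_\e$, so that $b_1>b_2>\cdots$. The Hodge index theorem, applied to the orthogonal complement of $B$ and $\phi$, gives $\xi_i^2\Theta_\e\le(2a_ib_i-b_i^2)/\delta$. The partial sums $\sum_{i\le l}r_ia_i$ are at most $\eta_\e$. Summation by parts then gives $\sum r_ia_ib_i\le3\eta_\e\max|b_i|$. With Bogomolov's inequality we obtain
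$$\sum r_ib_i^2\le6\eta_\e\max|b_i|-2\delta\,\ch_2(\cE)\Theta_\e .$$
Hence $b_1\to0$. On a very general fibre, every subsheaf has $\Theta_\e$-slope at most $b_1$ for all $\e$ in our sequence. We conclude by letting $\e\to0$.
\end{proof}

The first half of the next proof is close to Jinnouchi's flatness criterion for nef and big classes \cite{Jin}; we need in addition a bound on growth. The second half uses the residue sequence as in \cite{GKK}.

\begin{proposition}
Let $Z$ be a projective manifold of dimension $\nu\ge3$, let $L$ be nef and big, and let $Z^0$ be the complement of the null divisors. Consider an exact sequence
$$0\to\cO(-B)^{\oplus m}\to\cE\to\Omega^1_Z\to0,\qquad m\ge0,\quad B\cdot L^{\nu-1}>0 .$$
If $\cE$ is $L^{\nu-1}$-neutral and $\ch_2(\cE)L^{\nu-2}=0$, then $\pi_1(Z^0)$ has a linear representation with infinite image.
\end{proposition}
\begin{proof}
Let $\cF\subset\cE$ be saturated, of degree zero and of minimal positive rank. After blowing up over a subset of codimension at least $2$, we may assume that $\cF$ is a subbundle. We still have a map $\cE\to\Omega^1_Z$ with kernel $\cO(-B)^{\oplus m}$. The new divisors are null, so $\pi_1(Z^0)$ is unchanged. By Lemma 5, $\ch_2(\cF)L^{\nu-2}=0$.

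Fix a K\"ahler form $\omega$ and a smooth form $\lambda$ in the class $L$. By \cite{CT}, the union of the null subvarieties is an algebraic set, and there is a function $\psi\le0$ with analytic singularities exactly along it such that $\lambda+dd^c\psi\ge\delta\omega$ with $\delta>0$. Let $U$ be the complement of this set. It differs from $Z^0$ in codimension at least $2$, so $\pi_1(U)=\pi_1(Z^0)$.

\smallskip\noindent\underline{\it Stability.}
Write $L=A+D$ with $A$ ample and $D$ effective. A prime divisor $\Gamma\not\subset D$ satisfies $L^{\nu-1}\Gamma\ge A^{\nu-1}\Gamma$. So only finitely many $L^{\nu-1}$-degrees of effective divisors lie below a given bound. There is a fixed divisor $H$ such that $H-c_1(\cS)$ is effective for all $\cS\subset\cF$. Therefore the subsheaves of smaller positive rank, whose degrees are negative, have degree at most some $-c<0$. It follows that $\cF$ is stable for the K\"ahler class $L+\e[\omega]$ when $\e$ is small.

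\smallskip\noindent\underline{\it A flat bundle.}
By Yau's theorem there are K\"ahler forms $\omega_\e=\lambda+\e\omega+dd^c\varphi_\e$ with $\max\varphi_\e=0$ and $\omega_\e^\nu=c_\e\omega^\nu$. The constants $c_\e$ have a positive limit. On compact subsets of $U$ the $\omega_\e$ are uniformly equivalent to $\omega$ and bounded in $C^\infty$ \cite[\S5]{BEGZ}. Their Green functions are uniformly bounded below \cite[Theorem 1.1]{GPSS}. Thus, with $\Delta_\e=\tr_{\omega_\e}dd^c$, a function $w$ with $\Delta_\e w\ge-C$ exceeds its mean by at most a constant independent of $\e$.

Let $h_\e$ be a Hermite--Einstein metric on $\cF$ for $\omega_\e$ \cite{UY}. The Einstein constants and the numbers $\ch_2(\cF)[\omega_\e]^{\nu-2}$ tend to $0$. By the Chern--Weil formula, so do the $L^2$ norms of the curvatures. By $\e$-regularity \cite{Nj}, the curvatures tend to $0$ locally uniformly on $U$. Along a subsequence and up to unitary gauge, $(\cF,h_\e)$ converges on $U$ to a flat unitary bundle $\mathcal V$ \cite{Uh}.

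Fix a smooth metric $h_0$ on $\cF$. Let $u_\e$ be the squared norm of the identity map $(\cF,h_\e)\to(\cF,h_0)$. Scale $h_\e$ so that $\log u_\e$ has mean zero. We have
$$\Delta_\e\log u_\e\ge-C\,\tr_{\omega_\e}\omega-C,\qquad \Delta_\e(\psi-\varphi_\e)\ge\delta\,\tr_{\omega_\e}\omega-\nu .$$
The means of $\psi-\varphi_\e$ are bounded. Taking $w=\log u_\e+(C/\delta)(\psi-\varphi_\e)$, we get $u_\e\le C'e^{-C'\psi}$. So a subsequence of the identity maps converges to a holomorphic map $\sigma:\mathcal V\to\cF|_U$ with $|\sigma|^2\le C'e^{-C'\psi}$. By Fatou's lemma and the normalization, $\sigma\ne0$.

If $\mathcal V$ has infinite monodromy we are done. Otherwise it becomes trivial on a finite \'etale cover $U'\to U$. Extend this cover to a morphism $Z'\to Z$ with $Z'$ smooth and projective. We shall prove that $H^1(U',\C)\ne0$. A finite index subgroup of $\pi_1(U)$ then maps onto $\Z$, and an induced representation has infinite image.

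\smallskip\noindent\underline{\it A rational one-form.}
By the growth bound, $\sigma$ sends some flat section to a nonzero rational section $s$ of $\cE$ on $Z'$, regular on $U'$. Write its divisor as $D=D_+-D_-$, so that $\cO(D)$ is a saturated subsheaf of $\cE$. The components of $D_-$ are null. By neutrality those of $D_+$ are null too. Lemma 5 gives $D^2L^{\nu-2}=0$.

For the form $Q(x,y)=xyL^{\nu-2}$, the classes $D_\pm$ are orthogonal to $L$, and $Q(D_+,D_-)\ge0$. By the Hodge index theorem $Q(D_-,D_-)=0$, and so $D_-\in\ker Q$. Hence
\begin{equation}
\nu(L|_\Gamma)\le\nu-3\quad\text{for every component $\Gamma$ of }D_- .
\end{equation}
Since $\cO(D)$ has degree zero, it does not map into $\cO(-B)^{\oplus m}$. So $s$ defines a nonzero rational $1$-form $\theta$ on $Z'$ with poles only along $D_-$. After further blow-ups, (3) still holds for every polar divisor of $\theta$.

\smallskip\noindent\underline{\it The poles are logarithmic.}
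After such blow-ups, write $L=A+\sum e_iE_i$ with $A$ ample and $e_i>0$. We arrange that $E=\sum E_i$ has simple normal crossings and contains the exceptional locus and the preimage of $Z\setminus U$. Let $P=\sum p_iE_i$ be the smallest integral divisor such that $\theta$ is a section of $\Omega^1(\log E)(P)$. Suppose that $c=\max p_i/e_i$ is positive, and attained at $i=1$. Then $\theta$ has a pole along $E_1$, so $k=\nu(L|_{E_1})\le\nu-3$.

The line bundle $M=\cO(-P)|_{E_1}$ is numerically the sum of $c(A-L)|_{E_1}$ and an effective divisor. As $L^{k+1}E_1=0$, the numbers $(A-L)^2$ and $(A-L)A$ are positive on the cycle class $L^kA^{\nu-3-k}E_1$. Approximate this class by positive multiples of complete intersections in $E_1$. We see that $M$ is big on a general surface $S\subset E_1$ cut out by suitable very ample divisors.

Now $\theta$ gives a nonzero map from $M$ to the middle term of
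$$0\to\Omega^1_{E_1}(\log(E-E_1))\to\Omega^1_{Z'}(\log E)|_{E_1}\to\cO_{E_1}\to0 .$$
Its composition with the residue vanishes, because $M|_S$ is big. For general $S$ we obtain a big invertible subsheaf of $\Omega^1_S(\log(E-E_1))$. This contradicts the Bogomolov--Sommese theorem \cite[6.9]{EV}.

So $\theta$ is a logarithmic form. By Deligne's theorem it is closed, with nonzero class in $H^1(Z'\setminus E,\C)$. As $\theta$ is holomorphic on $U'$, we get $H^1(U',\C)\ne0$.
\end{proof}

\section{Nef classes of maximal nef dimension}
\begin{lemma}
Let $Y$ be a projective variety, $B$ an ample class and $L$ a nef class of maximal nef dimension. For all $a,\e>0$ there are $R>0$ and an ample $\Q$-class $A\preceq\e B+RL$ whose Seshadri constant at a very general point exceeds $a$.
\end{lemma}
\begin{proof}
By \cite[Theorem 3.1]{EKL}, it is enough that $A^rV\ge(2ra)^r$ for every subvariety $V$ of dimension $r\geq1$ through a very general point. Choose $A$ with $\frac\e2B+RL\preceq A\preceq\e B+RL$. The inequality holds for all $R$ when $B^rV$ is large. The remaining $V$ have finitely many numerical classes. Each has $LB^{r-1}V>0$, as one sees by cutting $V$ with hyperplanes through the point. So the inequality holds for them when $R$ is large.
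\end{proof}

\begin{lemma}
Let $W$ be a projective manifold of dimension $n$, $\omega$ an ample class and $L$ a nef class of maximal nef dimension.
\begin{enumerate}
\item[(i)] For every $\e>0$, the class $K_W+\e\omega+RL$ is big for $R$ large.
\item[(ii)] If $\gamma$ is a product of $n-1$ nef classes and $L\gamma=K_W\gamma=0$, then $\Omega^1_W$ is $\gamma$-neutral.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $A\preceq\frac\e2\omega+RL$ as in Lemma 6, with $a=2n$. If $K_W+A$ is not pseudo-effective, it is negative on a covering family of curves $C$ \cite{BDPP}. By the Miyaoka--Mori theorem \cite[II.5.8]{Ko}, through a very general point there is a rational curve of $A$-degree at most $2n(A\cdot C)/(-K_W\cdot C)<2n$. This contradicts the choice of $A$, and (i) follows.

Represent $A$ by a small multiple $\Delta$ of a smooth divisor. On a suitable finite cover, the orbifold cotangent bundle of $(W,\Delta)$ contains the pull-back of $\Omega^1_W$ and has determinant $K_W+\Delta$. Since this class is pseudo-effective, every quotient of the bundle has non-negative $\gamma$-degree \cite[Theorem 1.3]{CP}. So $c_1(\cS)\gamma\le(K_W+A)\gamma\le\e\,\omega\gamma$ for all $\cS\subset\Omega^1_W$. Let $\e\to0$.
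\end{proof}

Riemann--Roch was applied to nef classes with $c_2\ne0$ by Wilson \cite{Wi}. In the next proof we combine it with a count of initial monomials, as in the theory of Okounkov bodies \cite{LM}.

\begin{proposition}
Let $Y$ be a $\Q$-factorial terminal projective variety of dimension $n$, and $W\to Y$ a resolution which is an isomorphism over the smooth locus. Let $L\in N^1(Y)$ be nef of maximal nef dimension, with $\nu=\nu(L)\le n-2$, and put $d=n-\nu$. Suppose that $K_YL^\nu B^{d-1}=0$ for every ample $B$. Then
$$\ch_2(\Omega^1_W)\,L^\nu B_1\cdots B_{d-2}=0\qquad\text{for all }B_j\in N^1(Y).$$
\end{proposition}
\begin{proof}
Fix an ample Cartier divisor $B$ and put $\Theta=L^\nu B^{d-2}$. By polarization, $K_YL^\nu$ is zero against all products of classes from $Y$. Since $Y$ is smooth in codimension $2$, we get $K_WB\Theta=K_W^2\Theta=0$. By Lemmas 7 and 5,
$$c_2(W)\Theta=-\ch_2(\Omega^1_W)\Theta\ge0 .$$
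By polarization again, it is enough to prove the opposite inequality.

Take $A\preceq\e B+RL$ as in Lemma 6, with $a=n$. We claim that every ample Cartier divisor $D$ satisfies
\begin{equation}
h^0(Y,D)\le(D+A)^n/n!\,.
\end{equation}
Choose coordinates $z$ at a very general point. Order the monomials by degree and then lexicographically. The sections of $D$ have exactly $h^0(D)$ distinct initial monomials $z^\alpha$. For $k$ large and divisible, $kA$ separates $nk$-jets at the point \cite[5.1.17]{Laz}. So every $z^\beta$ with $0\le\beta_i<k$ is the initial monomial of a section of $kA$. The monomials $z^{k\alpha+\beta}$ are distinct, and they are initial monomials of sections of $k(D+A)$. Hence $h^0(k(D+A))\ge k^nh^0(D)$, and (4) follows as $k\to\infty$.

By Dirichlet's theorem there are Cartier divisors $M_j$ and numbers $q_j\to\infty$ with $M_j-q_jL\to0$. Fix an integer $t>0$ such that $tB-K_Y$ is ample, and apply (4) to $D=tB+M_j$. For large $j$, Kawamata--Viehweg vanishing and Riemann--Roch give $h^0(Y,D)=\int_We^D\td(W)$. Divide by $q_j^\nu$ and let $j\to\infty$. Since $L^{\nu+1}=0$, the term $RL$ disappears:
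$$\int_WL^\nu e^{tB}\,\td(W)\le(t+\e)^dL^\nu B^d/d!\,.$$
Now let $\e\to0$ and compare the two polynomials in $t$. The terms in $t^d$ agree, and the term in $t^{d-1}$ is zero. So $(K_W^2+c_2(W))\Theta\le0$, as required.
\end{proof}

\section{Proof of Theorem 1: first step}
From now on we assume the hypotheses of Theorem 1, and that $G$ is primitive. Let $L_i,\nu_i$ be as in Lemma 2, and put
$$L=L_1+L_2+L_3,\qquad\nu=\nu_1+\nu_2+\nu_3=\nu(L),\qquad m=n-\nu .$$
By Lemma 3 the $L_i$ have maximal nef dimension. We write $K=K_X$ and fix an ample divisor $\omega$. For a big class $D$, let $N_\sigma(D)$ be the negative part of its divisorial Zariski decomposition \cite[III.1]{Na}. It does not increase when a nef class is added to $D$, and $D-N_\sigma(D)$ is a limit of movable divisor classes.

\begin{lemma}
Let $\e>0$ be rational. For large $R$ the divisor $N_\e=N_\sigma(K+\e\omega+RL)$ does not depend on $R$. There is a birational contraction $X\dashrightarrow Y$ which contracts exactly the components of $N_\e$, such that $Y$ is projective, $\Q$-factorial and terminal, and each $L_i$ is the pull-back of a nef class of $Y$.
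\end{lemma}
Here pull-backs are compared on a common resolution.
\begin{proof}
Put $H=\e\omega$. Consider the Cartier classes $M$ for which there is $q>0$ such that both classes $H\pm8n(M-qL)$ are ample. By Dirichlet's theorem, $L$ is a limit of quotients $M/q$, so it lies in their span. Choose finitely many pairs $(M_j,q_j)$ with $L$ in the span of the $M_j$, and put $\xi_j=M_j-q_jL$. Take $R\ge8n\max q_j$ such that $K+H+RL$ is big (Lemma 7). Run a minimal model program with scaling for this class. It terminates with a model $Y$ \cite{BCHM}.

We show by induction that every step is trivial for all the $M_j$. If this holds for the previous steps, the $M_j$ are still Cartier and the $L_i$ are still nef on the current model. The previous steps are negative for $K+H$ and trivial for $\xi_j$. So the transforms of general boundaries in the classes $H\pm8n\xi_j$ are still klt. The next ray is negative for $K+H$. Choose the sign so that $\pm\xi_j\le0$ on it. By the bound on lengths \cite[3.8.1]{BCHM}, the ray contains a curve $C$ with
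$$-(K+H)\cdot C+8n\,|\xi_j\cdot C|\le2n .$$
Thus $|\xi_j\cdot C|\le1/4$. Also $RL\cdot C<-(K+H)\cdot C\le2n$, so $0\le q_jL\cdot C<1/4$. The integer $M_j\cdot C$ is therefore zero. It follows that $L$, and hence each nef class $L_i$, is trivial on the ray. This completes the induction.

So $Y$ is a minimal model of $K+H+R'L$ for every $R'\ge R$, with the same negative part. The components of this negative part are the contracted divisors. Finally, represent $H$ by a small multiple of a general smooth divisor. This gives a terminal pair whose boundary is not contracted. All steps are $(K+H)$-negative, so $Y$ is terminal.
\end{proof}

\begin{proposition}
There is a birational contraction $X\dashrightarrow Y$ to a $\Q$-factorial terminal projective variety such that the set of contracted divisors is $G$-invariant, the $L_i$ are pull-backs of nef classes of $Y$, and
$$K_YL_i^{\nu_i}B^{n-\nu_i-1}=0\qquad\text{for $i=1,2,3$ and all ample }B\in N^1(Y).$$
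\end{proposition}
\begin{proof}
In case (b) take $Y=X$. The number above is non-negative by Lemma 7(i), and non-positive by (b).

Assume (a). The divisor $N_\e$ increases as $\e$ decreases, and it has at most $\dim N^1(X)$ components. So its support is constant for $\e\le\e_0$. Let $Y$ be the model given by Lemma 8 for $\e_0$. For $g\in G$ there is an integer $C$ with $C^{-1}\omega\preceq g^*\omega\preceq C\omega$, and likewise for $L$. Hence $N_{C\e}\le g^*N_\e\le N_{\e/C}$. Therefore $G$ preserves the set of contracted divisors $\Gamma$, and also the limits $s_\Gamma\in(0,\infty]$ of their coefficients in $N_\e$ as $\e\to0$.

Fix $i$ and put $\Theta=L_i^{\nu_i}$. For large $R$ we have $N_\e\le N_\sigma(K+\e\omega+RL_i)$. So the class $D_\e=K+\e\omega+RL_i-N_\e$ is pseudo-effective, and
$$D_\e\Theta=(K+\e\omega-N_\e)\Theta .$$
Taking degrees, we see that $s_\Gamma<\infty$ whenever $\Gamma\Theta\ne0$. Put
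$$P=K-\sum_{\Gamma\Theta\ne0}s_\Gamma\Gamma .$$
This class is $G$-invariant, and $P\Theta=\lim D_\e\Theta$ contains a closed positive current.

Suppose that $P\Theta\ne0$. Let $\Theta'$ be a monomial in the $L_j$, divisible by $\Theta$ and of maximal degree, such that $P\Theta'\ne0$. Then $P\Theta'L=0$. Let $\Phi$ be the admissible form defined by $\Theta'$. The form $\Phi_P$ is nonzero and non-negative on nef classes. We check that $\Phi_{P,P}$ is non-negative on nef classes too.

For large $R$ the class $M_\delta=K+\delta\omega+RL-N_\delta$ is a limit of movable divisor classes. So $D_\e M_\delta\Theta'h\ge0$ for every product $h$ of nef classes of complementary degree. Letting $\e\to0$ and using $P\Theta'L=0$, we get
$$P(K+\delta\omega-N_\delta)\Theta'h\ge0 .$$
Letting $\delta\to0$ gives $P^2\Theta'h\ge0$. Thus $P$ is $\Phi$-positive, which contradicts Lemma 4.

Hence $P\Theta=0$. On a common resolution, the pull-backs of $P$ and $K_Y$ differ by divisors which are exceptional over $Y$. The projection formula gives $K_Y\Theta B^{n-\nu_i-1}=P\Theta B^{n-\nu_i-1}=0$.
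\end{proof}

\section{Proof of Theorem 1: second step}
Let $Y$ be as in Proposition 3. Fix a very ample divisor $H$ on $Y$ and put $B=2H$. For $z=(H_1,\dots,H_m)\in\mathcal P=|B|^m$, put $Y_z=H_1\cap\dots\cap H_m$; if $m=0$ this is $Y$. For general $z$ it is a normal variety of dimension $\nu$, on which $L$ is nef and big.

Call a prime divisor $E$ of $X$ or $Y$ {\it degenerate} if $\nu(L|_E)\le\nu-2$. On $Y$ this means that $L^{\nu-1}B^mE=0$. The degenerate divisors of $Y$ are finite in number, since any countable family of them cuts a very general $Y_z$ in distinct null divisors.

\begin{lemma}
For very general $z$, every null divisor of $Y_z$ lies in a degenerate divisor of $Y$.
\end{lemma}
\begin{proof}
We may assume $m\ge1$. Let $I=\{(y,z):y\in Y_z\}$. This is a bundle over $Y$ whose fibres $I_y$ are products of $m$ projective spaces. As $z$ is very general, a null divisor of $Y_z$ belongs to a component of the relative Chow variety of $I\to\mathcal P$ which dominates $\mathcal P$. All cycles of this component have $L^{\nu-1}$-degree zero, and so do their irreducible components. A general $Y_z$ has finitely many null divisors, so these cycles sweep out a prime divisor $\mathcal D\subset I$. For every $(y,z)\in\mathcal D$, the point $y$ lies on a subvariety of $Y_z$ of dimension $\nu-1$ and $L^{\nu-1}$-degree zero.

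Suppose that $\mathcal D$ dominates $Y$. Its general fibre is a hypersurface of $I_y$, of positive degree in one of the factors, say the first. So it meets every line of $I_y$ along which only $H_1$ varies. As $\mathcal D$ is closed, this holds for all $y$.

Take $H'\in|H|$ and $H_2,\dots,H_m\in|B|$ general, and put $V=H'\cap H_2\cap\dots\cap H_m$. The class $L$ is big on $V$, so some point $y\in V$ lies on no null subvariety of $V$. Let $(H''_t)$ be a pencil in $|H|$ which contains $H'$ and does not have $y$ as a base point. The points $z_t=(H'+H''_t,H_2,\dots,H_m)$ form a line of $I_y$. Near $y$, every $Y_{z_t}$ coincides with $V$ as a set. So this line misses $\mathcal D$, a contradiction.

Hence $\mathcal D$ is the preimage of a prime divisor $E$ of $Y$. The components of $E\cap Y_z$ are null, so $E$ is degenerate.
\end{proof}

\begin{proposition}
There is a non-empty $G$-invariant Zariski open set $U\subset X$ such that $\pi_1(U)$ has a linear representation with infinite image.
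\end{proposition}
\begin{proof}
Let $U$ be the complement of the contracted divisors and the degenerate divisors of $X$. These are finite in number. The set $U$ is $G$-invariant, because each $g^*L$ lies between two positive multiples of $L$. Let $Y^0$ be the smooth locus of $Y$ minus the degenerate divisors. The manifolds $U$ and $Y^0$ are isomorphic outside subsets of codimension at least $2$, so $\pi_1(U)=\pi_1(Y^0)$.

Let $W\to Y$ be a resolution which is an isomorphism over the smooth locus. Every monomial of degree at least $\nu-2$ in $L_1,L_2,L_3$ is divisible by some $L_i^{\nu_i}$. {\it This is where three classes are needed.} By Proposition 3 and Lemma 7(ii), $\Omega^1_W$ is neutral for each monomial of $L^{\nu-1}B^m$, and hence for $L^{\nu-1}B^m$. Proposition 2, applied to each $L_i$, gives
$$\ch_2(\Omega^1_W)L^{\nu-2}B^m=0,\qquad \ch_2(\Omega^1_W)L^{\nu-1}B^{m-1}=0\quad(\text{if }m\ge1).$$

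Let $Z\subset W$ be the preimage of a very general $Y_z$. It is a manifold of dimension $\nu\geq3$. By the second equality we may apply Lemma 5(ii) $m$ times in succession. Thus $\cE=\Omega^1_W|_Z$ is $L^{\nu-1}$-neutral. By the first equality, $\ch_2(\cE)L^{\nu-2}=0$. Proposition 1 applies to the conormal sequence of $Z$, so $\pi_1(Z^0)$ has an infinite linear image.

The divisors of $Z$ lying over the singular locus of $Y$ are null. With Lemma 9, this shows that $Z^0$ and $Y_z\cap Y^0$ agree outside subsets of codimension at least $2$. The Lefschetz theorem for quasi-projective manifolds \cite[II.5.1]{GM} then gives $\pi_1(Z^0)=\pi_1(Y_z\cap Y^0)=\pi_1(Y^0)$.
\end{proof}

\section{Proof of Theorem 1: third step}
We use three results on a quasi-projective manifold $U$.
\begin{itemize}
\item There is a canonical fibration of $U$, its core. The base is a point exactly when $U$ is special in Campana's sense, and it has dimension $\dim U$ exactly when $U$ is of log general type \cite[\S10]{Ca}. In the latter case $\mathrm{Aut}(U)$ is finite \cite[11.12]{Ii}.
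\item If $U$ is special, every linear representation of $\pi_1(U)$ over $\C$ has virtually nilpotent image \cite{CDY}.
\item If the logarithmic Kodaira dimension $\bar\kappa(U)$ is zero, the quasi-Albanese map is dominant with irreducible general fibres \cite[Theorem 28]{Kaw}.
\end{itemize}

\begin{proof}[End of the proof of Theorem 1]
Let $U$ be as in Proposition 4. Since $G$ is infinite, $U$ is not of log general type. Its core is $G$-invariant and $G$ is primitive, so $U$ is special. Hence $\pi_1(U)$ has an infinite virtually nilpotent quotient, and some subgroup of finite index has infinite abelianization.

The intersection of all subgroups of that index is characteristic. It defines a finite \'etale Galois cover $U'\to U$, with group $F$ and with $H^1(U',\C)\ne0$, to which all elements of $G$ lift. Let $\alpha:U'\to T$ be the quasi-Albanese map. The semi-abelian variety $T$ has positive dimension. The group $F$ and the lifts act on $T$ by affine automorphisms, and the lifts normalize $F$.

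The induced map $U\to T/F$ is $G$-equivariant and non-constant. By primitivity it is generically finite onto its image. Hence $\bar\kappa(U)=\bar\kappa(U')\ge0$. The logarithmic Iitaka fibration of $U$ is $G$-invariant and $\bar\kappa(U)<n$, so $\bar\kappa(U)=0$. Thus $\alpha$ is dominant with irreducible general fibres. Being generically finite, it is birational. So $X$ is equivariantly birational to $T/F$.

It remains to show that $T$ is an abelian variety. Its maximal algebraic subtorus $T_0$ gives an invariant fibration $T/F\to(T/T_0)/F$. So $T_0$ is trivial or equal to $T$. Suppose that $T_0=T$. The characters of $T$ define invertible functions on $U'$. A lift of $f_1$ acts on the normalization of $X$ in $U'$, and one of its iterates fixes every boundary divisor. This iterate multiplies each invertible function by a constant, so it acts on $T$ as a translation. Dynamical degrees are preserved by generically finite semi-conjugacies \cite{DN}. Hence $f_1$ has zero entropy, contrary to (2). So $T$ is an abelian variety and $(f_1,f_2)$ is Kummer.
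\end{proof}

\begin{proof}[Proof of the corollaries]
For Corollary 1, choose an equivariant dominant rational map $X\dashrightarrow X'$ with $\dim X'>0$ minimal. We may assume that its general fibres are irreducible. Take for $X'$ an equivariant resolution of the closure of the family of these fibres in the Chow variety of $X$. Then $G$ acts on $X'$ by automorphisms, and the action is primitive.

Let $f\in G$ be cohomologically hyperbolic, and let $f'$ be the induced map. By \cite{DN}, $d_p(f)=\max_jd_j(f')\,d_{p-j}(f|X')$, where the last factors are the relative degrees. If the maximum of the $d_j(f')$ were attained twice, so would be that of the $d_p(f)$. So $f'$ is cohomologically hyperbolic, and Theorem 1 applies on $X'$ whenever (2) holds there.

In Corollary 2, the group generated by $f$ and $g$ is primitive and the pair is not Kummer. By Theorem 1, some $f^ag^b$ with $(a,b)\ne(0,0)$ has zero entropy. As $f$ has positive entropy, $b\ne0$.
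\end{proof}

\end{document}
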